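\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{xcolor}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mydef}[1]{{\color{blue}#1}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Pic}{Pic}

\title[Four lines make rational curves dense]{Four lines make rational curves dense on Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study rational curves on hypersurfaces of degree $n+2$ in $\PP^{n+1}$. Their Zariski density was known for very general complex hypersurfaces, which gives no information over a countable field. We show that for $n\geq 9$, over any algebraically closed field, every hypersurface in a nonempty Zariski open set contains rational curves of every degree, and that these curves are Zariski dense. They arise from four lines through a point and are indexed by roots of the affine $E_8$ lattice. The construction extends to curves meeting the hypersurface only once. In characteristic zero we show that those are Zariski dense in $\PP^{n+1}$ for a general hypersurface of any dimension $n\geq2$.
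\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d:=n+2$ over an algebraically closed field $k$, so that $X$ is a Calabi--Yau variety of dimension $n$. Rational curves of each degree are expected to move on $X$ in families of dimension $n-3$, and one such family sweeps out a subvariety of codimension at least two. The problem we address is whether all the families together are Zariski dense. A property holds for a \mydef{general} hypersurface if it holds on a nonempty Zariski open set, and for a \mydef{very general} one if it holds outside a countable union of proper closed sets. Over $\overline{\mathbb Q}$ or $\overline{\mathbb F}_p$ such a union may contain every hypersurface.

For K3 surfaces, the existence of infinitely many rational curves was first proved in the very general case \cite{Chen}. Removing that hypothesis took the work of Bogomolov, Hassett and Tschinkel \cite{BHT}, of Li and Liedtke \cite{LL}, and of Chen, Gounelas and Liedtke \cite{CGL}. In higher dimension, Clemens \cite{Clemens} and Katz \cite{Katz} constructed infinitely many rigid rational curves on a very general quintic threefold. Zariski density on a very general complex hypersurface of any dimension $n\geq3$ is stated by Hassett and Tschinkel \cite[Theorem 14]{HT}, in a section credited to Coskun and Starr. They point out that their method needs an uncountable field \cite[Remark 11]{HT}. Ran \cite{Ran} constructed smooth rational curves with balanced normal bundle in every degree $m\geq 2n+1$, on an open set of hypersurfaces which depends on $m$. Each of these constructions deforms curves away from a singular hypersurface, and each new degree excludes a new closed set. We find one open set which works for all degrees.

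\begin{theorem}\label{Thm:Main}
Let $n\geq 9$ and let $k$ be algebraically closed, of any characteristic. A general hypersurface $X\subset\PP^{n+1}$ of degree $n+2$ has the following properties.
\begin{enumerate}
\item It contains an irreducible rational curve of every degree $m\geq1$.
\item For every infinite set $\mathcal M\subset\mathbb N$, the rational curves on $X$ whose degree lies in $\mathcal M$ are Zariski dense in $X$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Cor:Arithmetic}
Let $n\geq9$. Among the forms of degree $n+2$ in $n+2$ variables with integer coefficients of size at most $h$, the proportion defining a hypersurface with Zariski dense rational curves over $\overline{\mathbb Q}$ tends to $1$ as $h\to\infty$. For each prime $p$, the corresponding proportion of forms over $\mathbb F_{p^r}$, with curves over $\overline{\mathbb F}_p$, tends to $1$ as $r\to\infty$.
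\end{corollary}

We do not settle the cases $3\leq n\leq 8$, nor the case of an arbitrary smooth hypersurface.

An \mydef{affine line} in $\PP^{n+1}\setminus X$ is a rational curve whose normalization has exactly one point over $X$. Takahashi \cite{Takahashi} studied these when $X$ is a plane cubic, and Chen and Zhu \cite{CZ} asked which log K3 surfaces contain infinitely many. We answer the corresponding question for the complement of a general Calabi--Yau hypersurface in every higher dimension.

\begin{theorem}\label{Thm:Affine}
Let $n\geq2$ and let $k$ be algebraically closed of characteristic zero. The complement of a general hypersurface $X\subset\PP^{n+1}$ of degree $n+2$ contains an affine line of every degree. Those whose degree lies in any given infinite set are Zariski dense in $\PP^{n+1}$.
\end{theorem}

In both proofs $X$ stays fixed and we rescale around one of its points. In the limit, the equations for a curve become congruences modulo the factors of one polynomial, with one factor for each chosen line through the point. We solve this special fibre explicitly and pass to the other fibres by counting dimensions. Colouring the roots of a polynomial to solve a special fibre, and transferring the solutions in this way, is the technique used in \cite{Brysiewicz} to count polynomial osculants. Dimension counts also produce the curves in \cite{BHT,LL}. For four lines, our special fibre consists of the $(-2)$-curves in a family of rational surfaces. We control them by the period homomorphism of Looijenga \cite{Looijenga}, on the surfaces of type $E_8^{(1)}$ in Sakai's classification \cite{Sakai}. The use of $(-2)$-curves in a family of surfaces goes back to \cite{Clemens}.

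\section{Frames and roots}\label{Sec:Roots}

Let $V$ be a vector space with basis $v_1,\dots,v_4$ and put $e_i:=[v_i]\in\PP(V)$. For a quadratic form $q$ we write $q(x,y):=q(x+y)-q(x)-q(y)$.

A \mydef{frame} is a tuple of lines $\ell_i\ni e_i$ in $\PP(V)$ such that the quadrics which pass through each $e_i$ and are tangent there to $\ell_i$ form a pencil, whose base locus is a smooth curve $E$. Then $E$ has genus one and its tangent line at $e_i$ is $\ell_i$. Frames form an open subset $\mathcal A$ of $(\PP^2)^4$. We write $\Pic E$ additively and put
\[
\delta:=\OO_E(1)-e_1-e_2-e_3-e_4\in\Pic^0E .
\]
A frame is \mydef{nonresonant} if
\begin{equation}\label{Eq:Nonres}
j\delta+\sum c_ie_i\neq0\quad\text{for all }0\neq(j,c)\in\ZZ\times\ZZ^4\text{ with }\sum c_i=0,\ \sum c_i^2\leq8 .
\end{equation}
In particular $\delta$ then has infinite order. These are infinitely many conditions, but a single open condition on a family of frames ensures that some member satisfies them all.

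\begin{lemma}\label{Lem:Wall}
There is a nonempty smooth locally closed hypersurface $\mathcal Z\subset\mathcal A$ with the following properties.
\begin{enumerate}
\item The four lines of a frame in $\mathcal Z$ have no common point.
\item Let $\psi:\Sigma\to\mathcal A$ be a morphism from a smooth irreducible variety which meets $\mathcal Z$ transversally at some point. Then $\psi(\Sigma(K))$ contains a nonresonant frame for every uncountable algebraically closed field $K\supset k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every genus one curve $E$ with four distinct points $e_i$ and a class $\delta\in\Pic^0E$ with $2\delta\neq0$ comes from a frame. Indeed, embed $E$ by $\delta+\sum e_i$. The points span $\PP^3$ because $\delta\neq0$, and a quadric containing the divisor $2\sum e_i$ contains $E$ because $2\delta\neq0$.

Choose $N\in\{3,5\}$ invertible in $k$. The locus $\{N\delta=0\}$ is a proper subset of $\mathcal A$ which is locally defined by one equation, so it has pure dimension $7$. Remove from it the frames for which $E$ is supersingular, and those for which $\sum c_ie_i\in\ZZ\delta$ for some $c\neq0$ as in \eqref{Eq:Nonres}. These are finitely many closed conditions. Something remains, since we may take $E$ ordinary, $\delta$ of order $N$, and the $e_i$ general. Next remove the tuples of concurrent lines, which form a set of dimension $3$. Let $\mathcal Z$ be the smooth locus of what is left, with its reduced structure.

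In (2) we may shrink $\Sigma$ so that no curve $E$ is supersingular. The classes in \eqref{Eq:Nonres} with $c\neq0$ are nonzero at the point of transversality. The class $N\delta$ vanishes at that point, but by transversality it does not vanish identically. Suppose that $j\delta$ vanishes identically for some $j\neq0$. Then $N\delta$ is a section of the kernel of multiplication by $j$. On a family of ordinary elliptic curves this multiplication is a power of Frobenius followed by an \'etale map, and in characteristic zero it is \'etale. So the zero section is an open and closed subset of the kernel, and $N\delta$ vanishes identically, a contradiction. Hence each of the countably many classes in \eqref{Eq:Nonres} vanishes only on a proper closed subset of $\Sigma$.
\end{proof}

For the rest of this section, $k$ is uncountable and we fix a nonresonant frame. An \mydef{extension} of the frame is a smooth intersection of two quadrics $S\subset\PP(k\oplus V)$ with $S\cap\PP(V)=E$. It is a del Pezzo surface of degree four. Let $\widetilde S$ be its blowup at $e_1,\dots,e_4$, with exceptional curves $G_i$, and let $\widetilde E$ be the strict transform of $E$. The lattice $\Lambda=\Pic\widetilde S$ has an orthogonal basis $h,Q_1,\dots,Q_5,G_1,\dots,G_4$ with $h^2=1$ and all other squares $-1$. The hyperplane class is $H=3h-\sum Q_a$, and
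\[
\kappa:=H-\sum G_i=-K_{\widetilde S}
\]
is the class of $\widetilde E$. We have $\kappa^2=0$, and $\kappa^\perp$ is the affine $E_8$ lattice. It is negative semidefinite with radical $\ZZ\kappa$.

A \mydef{root} is a class $\alpha\in\kappa^\perp$ with $\alpha^2=-2$, and its \mydef{degree} is $H\cdot\alpha$. There are finitely many roots modulo $\kappa$ and $H\cdot\kappa=4$, so there are finitely many roots of each degree. Restriction to $\widetilde E$ defines a homomorphism $\rho:\Lambda\to\Pic E$ with $\rho(\kappa)=\delta$ and $\rho(G_i)=e_i$. A root is \mydef{active} if it lies in $\ker\rho$.

\begin{lemma}\label{Lem:Periods}
Some extension has no active root. For each $m\geq1$, some extension has exactly two active roots $\pm\alpha$, where $\alpha$ has degree $m$.
\end{lemma}

\begin{proof}
The classes
\begin{align*}
\alpha_0&=Q_1-Q_2, & \alpha_1&=Q_1-G_1,\\
\alpha_2&=h-Q_1-G_1-G_2, & \alpha_3&=h-G_1-G_2-G_3
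\end{align*}
are roots of degrees $0,1,2,3$. Write $m=4l+r$ with $0\leq r\leq3$ and put $\alpha=\alpha_r+l\kappa$. Let $\Lambda_0$ be the span of $\kappa$ and the $G_i$. The quotient $\Lambda/\Lambda_0$ has basis $h,Q_1,\dots,Q_4$ and $\alpha$ is primitive in it, so $\Lambda=\Lambda_0\oplus\ZZ\alpha\oplus\Lambda'$ for some $\Lambda'$.

We first construct an abstract homomorphism $\rho:\Lambda\to\Pic E$ with $\deg\rho(\beta)=\kappa\cdot\beta$. Put $\rho(\kappa)=\delta$, $\rho(G_i)=e_i$ and $\rho(\alpha)=0$. Send a basis of $\Lambda'$ to classes of the required degrees which are linearly independent modulo $\rho(\Lambda_0)$. This is possible because $\Pic^0E$ has infinite rank. A root $\beta\in\ker\rho$ then has the form
\[
\beta=a\alpha+j\kappa+\sum c_iG_i,\qquad \sum c_i=0,\qquad j\delta+\sum c_ie_i=0 .
\]
For any root $\beta$, put $m_i=\beta\cdot G_i$ and let $\bar\beta$ be its orthogonal projection to $\Lambda_0^\perp\otimes\mathbb Q$. Since $H\cdot\beta=\sum m_i$, we have
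\[
-\bar\beta^2=2-\sum m_i^2+\tfrac14\Big(\sum m_i\Big)^2\leq2 .
\]
For $\alpha$ this number is $2-r+r^2/4\geq1$. As $\bar\beta=a\bar\alpha$, we get $|a|\leq1$. The triangle inequality in $\kappa^\perp$ now gives $\sum c_i^2=-(\beta-a\alpha)^2\leq8$. By nonresonance $(j,c)=0$, so $\beta=\pm\alpha$. If instead we choose $\rho(\alpha)$ independent of $\rho(\Lambda_0\oplus\Lambda')$, then $a=0$ and the same argument shows that $\ker\rho$ contains no root.

It remains to realize either homomorphism. Embed $E$ in the plane by $\rho(h)$ and blow up the five points $\rho(Q_a)$. The roots $Q_a-Q_b$ and $h-Q_a-Q_b-Q_c$ have degree zero, so they are not in $\ker\rho$. Thus the points are distinct and no three are collinear, and the blowup $S$ is a del Pezzo surface of degree four. It contains $E$ as an anticanonical curve, and $-K_S$ restricts to $\rho(H)=\OO_E(1)$. Since $H^1(S,\OO_S)=0$, the anticanonical embedding makes $S$ an extension, and its restriction homomorphism is $\rho$.
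\end{proof}

\begin{lemma}\label{Lem:Curves}
Every irreducible curve on $\widetilde S$ disjoint from $\widetilde E$ is a smooth rational curve whose class is an active root. If $\pm\alpha$ are the only active roots and $\alpha$ has positive degree, then $\alpha$ is the class of such a curve.
\end{lemma}

\begin{proof}
Such a curve $C$ has $C\cdot\kappa=0$ and $\rho(C)=0$. As $\delta$ has infinite order, $C$ is not a multiple of $\kappa$, so $C^2<0$. Adjunction gives the first claim.

For the second, consider
\[
0\to\OO(\alpha-\kappa)\to\OO(\alpha)\to\OO_{\widetilde E}\to0 .
\]
Since $H$ is nef, neither $-\alpha$ nor $-\alpha-\kappa$ is effective. By Serre duality $h^2(\alpha-\kappa)=h^2(\alpha)=0$. The sequence gives $h^1(\alpha)\geq1$, and Riemann--Roch gives $\chi(\alpha)=0$, so $\alpha$ is effective. Since $\widetilde E$ is nef and $\alpha\cdot\kappa=0$, a divisor in this class is $j\widetilde E+D$ with $D$ disjoint from $\widetilde E$. Applying $\rho$ gives $j\delta=0$, so $j=0$. Each component of $D$ is an effective active root and so has class $\alpha$. Hence $D$ is reduced and irreducible.
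\end{proof}

\section{Models and the main theorem}\label{Sec:Main}

Let $X=\{F=0\}$ have degree $d=n+2$, and let $p$ be a smooth point of $X$. In coordinates $(x_0:y_1:\dots:y_{n+1})$ with $p=(1:0:\dots:0)$ we write
\[
F=\sum_{s=1}^d x_0^{d-s}f_s(y),\qquad f:=\sum_{s=1}^d f_s,\qquad T:=\ker f_1 ,
\]
where $f_s$ is a form of degree $s$. We treat rational curves and affine lines together by solving $F=\omega$ in polynomials, where $\omega\in\{0,1\}$. When $\omega=1$ we assume that $k$ has characteristic zero.

\begin{definition}\label{Def:Direction}
An \mydef{$\omega$-direction} at $p$ is a nonzero vector $v$ with
\[
f_1(v)=\dots=f_{d-1}(v)=0,\qquad f_d(v)=\omega .
\]
Let $g_s$ be the differential of $f_s$ at $v$, and put $g_{d+1}:=0$. The linear forms $g_1,\dots,g_{d-\omega}$ vanish at $v$, and we call $v$ \mydef{simple} if their span has dimension $n$. Their \mydef{relations} $\sum\lambda_sg_s=0$ then form a space of dimension $2-\omega$. We put
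\[
\pi_\lambda:=\sum_{s=1}^{d-\omega}\lambda_sg_{s+1},\qquad W(v):=T\cap\bigcap_\lambda\ker\pi_\lambda .
\]
\end{definition}

A $0$-direction gives a line on $X$ through $p$, and a $1$-direction gives a line meeting $X$ only at $p$. Fix simple $\omega$-directions $v_1,\dots,v_r$ and integers $m_i\geq0$ with sum $m\geq1$.

\begin{definition}\label{Def:Model}
A \mydef{model} of degree $m$ is a tuple $(P_1,\dots,P_r,Y)$, where the $P_i\in k[t]$ are monic and pairwise coprime of degrees $m_i$, and $Y\in T[t]$ has degree at most $m$. For each $i$ we require that
\begin{equation}\label{Eq:Model}
Y=u_iv_i+P_iZ_i,\qquad \pi_\lambda(Z_i)\equiv0\pmod{P_i}\quad\text{for all relations $\lambda$ at $v_i$},
\end{equation}
for some $Z_i\in T[t]$ and some $u_i\in k[t]$ coprime to $P_i$, with $u_i=1$ if $\omega=1$. Put $P:=\prod P_i$. The model is \mydef{regular} if the map $(P:Y):\PP^1\to\PP(k\oplus T)$ is birational onto its image, and the set of models with the same $m_i$ has dimension at most $n$ at this point.
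\end{definition}

The map $(P:Y)$ has no base points, so it has degree $m$. The bound $n$ is the expected dimension $n-3$ plus the dimension of the group of reparametrizations.

\begin{lemma}\label{Lem:Gluing}
If $(P_1,\dots,P_r,Y)$ is a regular model, then $(0,P_1,\dots,P_r,Y)$ lies in the closure of the set of tuples $(\eps,P_1,\dots,P_r,Y)$ such that $\eps\neq0$,
\begin{equation}\label{Eq:Target}
F(P,\eps Y)=\omega\eps^d ,
\end{equation}
and $(P:\eps Y)$ parametrizes a curve of degree $m$ birationally.
\end{lemma}

\begin{proof}
We work in the affine space of all tuples with $P_i$ monic of degree $m_i$ and $Y\in k[t]^{n+1}$ of degree at most $m$. It has dimension $dm+n+2$. We will give $dm+1$ equations which, on an open set, imply \eqref{Eq:Target} and define the models when $\eps=0$.

Expand in base $P$,
\[
f_s(Y)=\sum_{l=0}^sR_{s,l}P^l,\qquad \deg R_{s,l}<m .
\]
The coefficients of the $R_{s,l}$ are polynomials in those of the $P_i$ and $Y$, and $R_{s,s}$ does not depend on $t$. Collecting powers of $P$ gives
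\begin{equation}\label{Eq:Expand}
F(P,\eps Y)=\eps\,\Phi_0P^d+\sum_{s=1}^d\eps^s\Phi_sP^{d-s},
\end{equation}
where
\[
\Phi_0:=\sum_{s=1}^d\eps^{s-1}R_{s,s},\qquad \Phi_s:=\sum_{l=0}^{d-s}\eps^lR_{s+l,l}\quad(1\leq s\leq d).
\]

Fix $i$, and let $g_s$ refer to $v_i$. Choose $I\subset\{1,\dots,d-\omega\}$ such that the $g_s$ with $s\in I$ are a basis of the span of $g_1,\dots,g_{d-\omega}$. The corresponding $f_s$ generate the maximal ideal of the point $[v_i]\in\PP^n$. So for some $D$, and for each of the $2-\omega$ remaining indices $c$, there is an identity
\begin{equation}\label{Eq:Syzygy}
\sum_{s\in I\cup\{c\}}A_{c,s}f_s=0,\qquad A_{c,c}(v_i)\neq0,
\end{equation}
in which $A_{c,s}$ is a form of degree $D-s$. Differentiating at $v_i$ shows that the vectors $\lambda_c:=(A_{c,s}(v_i))_s$ are a basis of the relations. Put
\[
J_c:=\sum_sA_{c,s}(Y)\,\frac{\Phi_s-R_{s,0}}{\eps},
\]
which is a polynomial in $\eps$. Since $R_{s,0}\equiv f_s(Y)\pmod P$, Equation \eqref{Eq:Syzygy} gives
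\begin{equation}\label{Eq:Divide}
\eps J_c\equiv\sum_sA_{c,s}(Y)\Phi_s\pmod{P_i}.
\end{equation}
Our system consists of the equation $\Phi_0=0$ and, for each $i$, the following $d$ congruences modulo $P_i$:
\begin{equation}\label{Eq:System}
\Phi_s\equiv0\ \ (s\in I),\qquad J_c\equiv0\ \ (\text{all }c),\qquad \Phi_d\equiv1\ \ (\text{if }\omega=1).
\end{equation}
These are $dm+1$ scalar equations.

Let $\Xi_i$ be the punctured line $k^*v_i$ if $\omega=0$, and the point $v_i$ if $\omega=1$. Since $v_i$ is simple, $\Xi_i$ has an open neighbourhood $\Omega_i\subset k^{n+1}$ in which it is cut out, as a reduced scheme, by $f_1=\dots=f_{d-1}=f_d-\omega=0$. We may assume that the $A_{c,c}$ have no zero on $\Omega_i$. Restrict to the open set of tuples for which the $P_i$ are pairwise coprime, $Y$ maps the roots of $P_i$ into $\Omega_i$, and $(P:Y)$ is birational onto its image. It contains the given model. On this set, \eqref{Eq:Divide} and \eqref{Eq:System} imply that $\Phi_s\equiv0$ for $s<d$ and $\Phi_d\equiv\omega$ modulo every $P_i$, and hence modulo $P$. As $\deg\Phi_s<m$, these congruences are equalities. By \eqref{Eq:Expand}, every solution satisfies \eqref{Eq:Target}.

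Now set $\eps=0$. The equalities just obtained say that $R_{s,0}=0$ for $s<d$ and $R_{d,0}=\omega$. By the choice of $\Omega_i$, they are equivalent to $Y=u_iv_i+P_iZ_i$ for all $i$, with $u_i$ as in Definition \ref{Def:Model} and $Z_i\in k[t]^{n+1}$. Given this, $\Phi_0=R_{1,1}=0$ says that $f_1(Y)=0$, so that $Y$ and $Z_i$ lie in $T[t]$. Comparing the Taylor expansion of $f_s(u_iv_i+P_iZ_i)$ with its expansion in base $P$ gives
\[
(P/P_i)\,R_{s,1}\equiv u_i^{s-1}g_s(Z_i)\pmod{P_i}.
\]
At $\eps=0$ we have $J_c=\sum_sA_{c,s}(Y)R_{s+1,1}$, where $R_{d+1,1}:=0$. Therefore
\[
(P/P_i)\,J_c\equiv\sum_su_i^{D-s}A_{c,s}(v_i)\,u_i^{s}g_{s+1}(Z_i)=u_i^D\pi_{\lambda_c}(Z_i)\pmod{P_i}.
\]
So the solutions with $\eps=0$ in our open set are exactly the models in it.

Every component of the solution set has dimension at least $n+1$. By regularity, no component through the given model lies in $\{\eps=0\}$.
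\end{proof}

\begin{remark}\label{Rem:Leading}
Suppose that $F$ is irreducible and that a polynomial $\phi(y)$ is not divisible by $f$. Then $\phi$ is nonzero in $\OO_{X,p}$. If its lowest homogeneous part is divisible by $f_1$, subtracting a multiple of $f$ raises its order. By Krull's intersection theorem this process stops. Thus $\phi$ agrees on $X$ with a polynomial whose lowest homogeneous part $\phi_0$ does not vanish identically on $T$.
\end{remark}

Until the proof of Theorem \ref{Thm:Main} we take $\omega=0$, except in Lemma \ref{Lem:Smooth}. In this case $v\in W(v)$.

\begin{definition}\label{Def:Star}
A \mydef{star} on $X$ is a smooth point $p$ together with linearly independent simple $0$-directions $v_1,\dots,v_4$, with span $V$, such that:
\begin{enumerate}
\item $f_1$ and the eight forms $\pi_\lambda$, taken over bases of the relations at the four $v_i$, are linearly independent;
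\item the spaces $\ell_i:=\PP(V\cap W(v_i))$ are lines and form a frame.
\end{enumerate}
\end{definition}

\begin{theorem}\label{Thm:Star}
Let $k$ be uncountable and $F$ irreducible. If $X$ has a star whose frame is nonresonant, then $X$ has both properties in Theorem \ref{Thm:Main}.
\end{theorem}

\begin{proof}
We first place the models on extensions of the frame. Write $W_i=W(v_i)$, and let $q_1,q_2$ span the pencil of quadrics through $E$. As $E$ is smooth with tangent line $\ell_i$, the forms $q_1(v_i,\cdot)$ and $q_2(v_i,\cdot)$ cut out $V\cap W_i$ in $V$. The map $V\to T/W_i$ is onto, so they extend uniquely to linear forms on $T$ cutting out $W_i$. Using a complement of $V$, extend $q_1,q_2$ to quadratic forms on $T$ such that the $q_a(v_i,\cdot)$ are these linear forms. By Definition \ref{Def:Star}(1), the eight forms $q_a(v_i,\cdot)$ are independent on $T$.

Let $B:=T/V\times k^2$, which has dimension $n-2$. For $b=(\bar y,\beta_1,\beta_2)\in B$, define $S_b\subset\PP(k\oplus T)$ by
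\[
y\equiv x_0\bar y\pmod V,\qquad q_1(y)=\beta_1x_0^2,\qquad q_2(y)=\beta_2x_0^2 .
\]
This is an intersection of two quadrics in a $\PP^4$, and it meets $\{x_0=0\}$ in $E$. The affine parts of the $S_b$ are the fibres of a map $T\to B$. Every extension of the frame occurs among the $S_b$, up to an isomorphism fixing $E$. Indeed, an extension has equations $q_a(v)+x_0l_a(v)+c_ax_0^2=0$ with $l_a\in V^*$. By the independence above, some $y\in T$ has $q_a(\cdot,y)|_V=l_a$ for $a=1,2$, and $(x_0:v)\mapsto(x_0:v+x_0y)$ is the required isomorphism. Let $B^\circ\subset B$ be the nonempty open set where $S_b$ is smooth.

Suppose that $Y=u_iv_i+P_iZ_i$ with $u_i$ coprime to $P_i$. Then
\[
q_a(Y)=u_iP_i\,q_a(v_i,Z_i)+P_i^2q_a(Z_i),
\]
so the congruences in \eqref{Eq:Model} hold exactly when $P_i^2$ divides $q_1(Y)$ and $q_2(Y)$. For a model, $P^2$ therefore divides $q_a(Y)$, and $P$ divides $Y$ modulo $V$. The quotients are constant for reasons of degree. So every model maps into some $S_b$, where $b$ is the image of the coefficient of $t^m$ in $Y$. The preimage of $e_i$ is the scheme $\{P_i=0\}$. If $b\in B^\circ$, the lift to $\widetilde S_b$ thus pulls $G_i$ back to $\{P_i=0\}$ and misses $\widetilde E$. Conversely, a nonconstant map $\PP^1\to\widetilde S_b\setminus\widetilde E$ which does not send $\infty$ into any $G_i$ gives a model, with $P_i$ the equation of the preimage of $G_i$.

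Next we find regular models. The sixteen lines of $S_b$ form a finite \'etale cover of $B^\circ$, and they generate $\Pic S_b$. Over a connected finite \'etale cover $\widehat B\to B^\circ$ we may therefore identify every $\Pic\widetilde S_b$ with $\Lambda$. Each root $\beta$ then gives a morphism $\rho(\beta):\widehat B\to\Pic^0E$. By Lemma \ref{Lem:Periods} it is not identically zero, so its zero locus is empty or of pure codimension one. Hence the set $D_m\subset B^\circ$ where some root of degree $m$ is active is closed of dimension at most $n-3$.

Call $b\in B^\circ$ \mydef{$m$-good} if $\widetilde S_b$ has exactly two active roots, of degrees $\pm m$. Lemma \ref{Lem:Periods} gives an $m$-good point $b_m$ for each $m\geq1$. Choose a point of $\widehat B$ above it, with active roots $\pm\alpha$, and a component of $\{\rho(\alpha)=0\}$ through that point. Every root other than $\pm\alpha$ is active only on a proper closed subset of this component. Its image is thus a prime divisor $B_m\subset D_m$ in which the $m$-good points are dense. The divisors $B_m$ are distinct, because $b_m\notin D_{m'}$ for positive $m'\neq m$.

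If $b$ is $m$-good, Lemma \ref{Lem:Curves} gives a smooth rational curve of degree $m$ in $\widetilde S_b\setminus\widetilde E$, and a parametrization of it is a model. Nearby models are birational onto their images and lie over points $b'\in B^\circ$. By Lemma \ref{Lem:Curves}, each of them parametrizes a $(-2)$-curve whose class is an active root of degree $m$. So $b'\in D_m$, and there are finitely many such curves for each $b'$. The set of nearby models has dimension at most $(n-3)+3$, and our model is regular. Lemma \ref{Lem:Gluing} now gives a rational curve of degree $m$ on $X$.

Finally, suppose that the rational curves with degree in $\mathcal M$ are not dense. Then some polynomial $\phi(y)$, not divisible by $f$, vanishes on their affine parts. Choose it as in Remark \ref{Rem:Leading}, with lowest part $\phi_0$ of degree $\nu$. The expression $\eps^{-\nu}P^{\deg\phi}\phi(\eps Y/P)$ is a polynomial in $\eps$, $P$ and $Y$. It vanishes on the tuples in Lemma \ref{Lem:Gluing} when $m\in\mathcal M$. Setting $\eps=0$ shows that $\phi_0(Y)=0$ for every regular model with degree in $\mathcal M$.

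Since $\phi_0|_T\neq0$, there is a proper closed set $B'\subset B$ such that $\phi_0$ does not vanish identically on $S_b$ for $b\notin B'$. Only finitely many $B_m$ lie in $B'$. So we may choose $m\in\mathcal M$ with $m>4\nu$ and an $m$-good point $b\notin B'$. Then $\phi_0$ cuts out a divisor of degree $4\nu$ on $S_b$ which contains a curve of degree $m$. This is impossible.
\end{proof}

It remains to find a nonresonant star on a general hypersurface. Let $\mathcal F$ be the space of polynomials $f(y)$ of degree at most $d$. Let $\mathcal J$ be the scheme of tuples $(f,p,v_1,\dots,v_r)$, with $p,v_i\in k^{n+1}$, such that $f(p+\tau v_i)=\omega\tau^d$ identically in $\tau$. The forms $f_s$ now refer to the expansion at $p$, and we write $g_{i,s}$ for the differentials at $v_i$.

\begin{lemma}\label{Lem:Smooth}
Suppose that at a point of $\mathcal J$ the $v_i$ are simple, and that $f_1$ and the $(2-\omega)r$ forms $\pi_\lambda$ are linearly independent. Then $\mathcal J\to\mathcal F$ is smooth at this point. Every $\theta\in\bigcap W(v_i)$ is the $p$-component of a tangent vector to the fibre.
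\end{lemma}

\begin{proof}
There are $1+rd$ equations. Their derivatives in the direction $(\theta,\dot v_1,\dots,\dot v_r)$ are
\begin{equation}\label{Eq:Tangent}
f_1(\theta),\qquad g_{i,s}(\dot v_i)+g_{i,s+1}(\theta)\quad(1\leq s\leq d).
\end{equation}
Varying $\dot v_i$ fills out the annihilator of the relations at $v_i$. Here we use that for $\omega=1$ no linear dependence involves $g_{i,d}$, since $g_{i,d}(v_i)=d\neq0$. Pairing \eqref{Eq:Tangent} with a relation $\lambda$ gives $\pi_\lambda(\theta)$. So the linear map \eqref{Eq:Tangent} is onto, and its kernel projects onto $\bigcap W(v_i)$.
\end{proof}

For $\omega=0$ and $r=4$, the stars form an open subset $\mathcal J^\circ\subset\mathcal J$ which is smooth over $\mathcal F$. Taking the frame in the basis $v_1,\dots,v_4$ defines a morphism $\psi:\mathcal J^\circ\to\mathcal A$.

\begin{lemma}\label{Lem:Transverse}
If $n\geq9$, there is a star with frame in $\mathcal Z$ at which the restriction of $\psi$ to the fibre of $\mathcal J^\circ\to\mathcal F$ is transversal to $\mathcal Z$.
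\end{lemma}

\begin{proof}
Take $p=0$ and let $v_1,\dots,v_4$ be the first four coordinate vectors. Choose $(\ell_1,\dots,\ell_4)\in\mathcal Z$. Some tangent vector to one of the four factors $\PP^2$, say the first, is not tangent to $\mathcal Z$. It is tangent to the pencil of lines through $e_1$ in some plane. Choose equations $\pi_i,\pi_i'\in V^*$ for each $\ell_i$ such that $\{\pi_1=0\}$ is that plane. Let $u$ be a linear form in $y_2,y_3,y_4$ which does not vanish identically on $\ell_1$. The first order deformation $\{\pi_1=\pi_1'+\eta u=0\}$ of $\ell_1$, where $\eta^2=0$, gives a tangent vector $\xi$ to $\mathcal A$ which is not tangent to $\mathcal Z$.

The $\ell_i$ have no common point, so the eight forms $\pi_i,\pi_i'$ span $V^*$. They can therefore be extended to linearly independent forms in $y_1,\dots,y_8$. For each $i$ put
\[
g_{i,1}=y_{n+1},\qquad g_{i,2}=0,\qquad g_{i,3}=\pi_i,\qquad g_{i,4}=0,\qquad g_{i,5}=\pi_i' .
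\]
Choose the $n-3$ forms $g_{i,6},\dots,g_{i,d}$ so that they complete $y_{n+1},\pi_i,\pi_i'$ to a basis of the forms vanishing at $v_i$. For $c\in k$ let
\[
f:=y_{n+1}+\sum_{i=1}^4\sum_{s=3}^dy_i^{s-1}g_{i,s}(y)+c\,y_1^4\,y_9\,u(y).
\]
Each $v_i$ is a simple $0$-direction whose differentials are the $g_{i,s}$. The relations are spanned by $g_{i,2}=0$ and $g_{i,4}=0$, and the corresponding forms $\pi_\lambda$ are $\pi_i$ and $\pi_i'$. So for every $c$ we have a star with the chosen frame.

Since $n\geq9$, the ninth coordinate vector $\theta$ lies in $\bigcap W(v_i)$. Extend it to a tangent vector $(\theta,\dot v_1,\dots,\dot v_4)$ to the fibre. By \eqref{Eq:Tangent}, the same vector works for every $c$. Along it, $g_{i,s}$ is the coefficient of $\tau^{s-1}$ in the differential of $f$ at
\[
\eta\theta+\tau(v_i+\eta\dot v_i).
\]
The term $c\,y_1^4y_9u$ contributes nothing when $i\neq1$. When $i=1$ it adds $c\eta u$ to $g_{1,5}$, adds a multiple of $\eta$ to $g_{1,6}$, and changes nothing else. Every relation $\lambda$ over $k[\eta]$ has $\lambda_5\equiv\lambda_6\equiv0\pmod\eta$. So the relations do not depend on $c$, and $\pi_\lambda$ changes by $\lambda_4c\eta u$. Thus the image of our tangent vector under the differential of $\psi$ is $\xi_0+c\xi$, with $\xi_0$ independent of $c$. For $c=0$ or for $c=1$ it is not tangent to $\mathcal Z$.
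\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
The transversality in Lemma \ref{Lem:Transverse} is an open condition on $\psi^{-1}(\mathcal Z)$. Where it holds, $\psi^{-1}(\mathcal Z)\to\mathcal F$ is smooth and hence open. So every $f$ in a nonempty open set $U\subset\mathcal F$ has a star with this property. Shrink $U$ so that the corresponding hypersurfaces are smooth.

Fix $f\in U(k)$ and an uncountable algebraically closed field $K\supset k$. Apply Lemma \ref{Lem:Wall} to the component through this star of the fibre of $\mathcal J^\circ$ over $f$. It shows that $X_K$ has a nonresonant star, so Theorem \ref{Thm:Star} applies to $X_K$. For a proper closed set $X'\subset X$, the birational parametrizations of degree $m$ curves on $X$ not contained in $X'$ form a scheme of finite type over $k$. If it has a $K$-point, it has a $k$-point. Both properties therefore hold over $k$.
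\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Arithmetic}]
The complement of $U$ lies in the zero set of a nonzero polynomial in the coefficients, of some degree $D$. If the coefficients range over a finite set $A$, this polynomial vanishes on a proportion at most $D/|A|$ of the forms.
\end{proof}

\section{Affine lines}\label{Sec:Affine}

Now let $\omega=1$ and let $k$ have characteristic zero. A solution of \eqref{Eq:Target} with $\eps\neq0$ meets $X$ only at $t=\infty$, so it parametrizes an affine line. Its point on $X$ is $(1:\eps Y_m)$, where $Y_m$ is the coefficient of $t^m$ in $Y$.

A simple $1$-direction $v$ has one form $\pi_\lambda$ up to scale. If $\zeta^d=1$, then $\zeta v$ is again a simple $1$-direction. Its differentials are $\zeta^{s-1}g_s$, so it has the same form $\pi_\lambda$. One line thus provides several directions, and two lines will be enough.

A \mydef{cross} on $X$ is a smooth point with two simple $1$-directions $v,w$, with forms $\pi,\varpi$ respectively, such that
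\[
\pi(v)\neq0,\qquad \pi(v)\varpi(w)-\pi(w)\varpi(v)\neq0 .
\]

\begin{lemma}\label{Lem:Cross}
For $n\geq2$, a general hypersurface of degree $n+2$ has a cross.
\end{lemma}

\begin{proof}
Being a cross is an open condition on $\mathcal J$, and it implies that $f_1,\pi,\varpi$ are independent. By Lemma \ref{Lem:Smooth} it suffices to give one example. Take
\begin{equation}\label{Eq:Cross}
f=y_{n+1}+y_1y_2+\sum_{s=3}^n(y_1^{s-1}+y_2^{s-1})y_s+y_1^d+y_2^d ,
\end{equation}
and let $v,w$ be the first two coordinate vectors. At each of them $g_1,\dots,g_n$ are independent and $g_{n+1}=0$. Hence $\pi$ and $\varpi$ are nonzero multiples of $y_1$ and $y_2$.
\end{proof}

\begin{lemma}\label{Lem:Chebyshev}
Suppose that $X$ has a cross. For each $m\geq1$ there are regular models of degree $m$, and their coefficients $Y_m$ contain dense subsets of at least $m/2$ distinct hyperplanes in $T$.
\end{lemma}

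\begin{proof}
Normalize $\pi(v)=1$. Put $\gamma:=\pi(w)$ and $\Delta:=\varpi(w-\gamma v)\neq0$. Since $d\geq4$, we may choose distinct $d$th roots of unity $\zeta_1,\zeta_2$ different from $\gamma$. We use the directions $\zeta_1v,\zeta_2v,w$, with $P_3=t-a$ and $m_1+m_2=m-1$. In terms of $z:=\pi(Y)$, the conditions \eqref{Eq:Model} read
\begin{gather*}
z\equiv\zeta_i\pmod{P_i^2}\quad(i=1,2),\qquad Y\equiv zv\pmod{P_1P_2},\\
Y(a)=w,\qquad \varpi(Y'(a))=0 .
\end{gather*}
We consider the open set of models with $\deg z=m$. There $z'$ is a nonzero constant multiple of $P_1P_2$, so
\[
Y=zv+z'\cdot\big(\mathbf a+(t-a)\mathbf b\big),\qquad \mathbf a,\mathbf b\in W(v).
\]
The conditions at $t=a$ become
\begin{equation}\label{Eq:AtA}
z(a)=\gamma,\qquad \mathbf a=\frac{w-\gamma v}{z'(a)},\qquad \varpi(\mathbf b)=-\varpi(v)-\Delta\frac{z''(a)}{z'(a)^2}.
\end{equation}
Given $z$, there are finitely many choices of $P_1,P_2,a$. The form $\varpi$ is nonzero on $W(v)$ because $\Delta\neq0$, so $\mathbf b$ then ranges over an affine space of dimension $n-2$.

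The polynomials $z$ which occur form a set of dimension at most two. Indeed,
\[
(z-\zeta_1)(z-\zeta_2)=q\,z'^2
\]
for a quadratic polynomial $q$ with leading coefficient $1/m^2$. Differentiating shows that $z_0:=z-(\zeta_1+\zeta_2)/2$ satisfies $2z_0=q'z_0'+2qz_0''$. By comparing leading terms, every nonzero polynomial solution of this linear equation has degree $m$. So $q$ determines $z_0$ up to scale, and the identity $z_0^2-qz_0'^2=(\zeta_1-\zeta_2)^2/4$ determines it up to sign. Thus our models form a set of dimension at most $n$. The point $(0:w)$ has the single reduced preimage $t=a$, so $(P:Y)$ is birational onto its image. All of these models are therefore regular.

To construct some, let $\mathsf T$ be the Chebyshev polynomial of degree $m$ and put
\[
z(t)=\frac{\zeta_1+\zeta_2}2+\frac{\zeta_1-\zeta_2}2\,\mathsf T(\mu t),\qquad\mu\neq0 .
\]
The critical points of $z$ are simple and their values lie in $\{\zeta_1,\zeta_2\}$. Let $P_i$ collect those with value $\zeta_i$. With $x=\mu a$, the equation $z(a)=\gamma$ reads $\mathsf T(x)=\chi$ for some $\chi\neq\pm1$. It has $m$ distinct solutions, none of them critical. Each solution, together with any $\mathbf b$ satisfying \eqref{Eq:AtA}, gives a model.

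Let $z_m$ be the leading coefficient of $z$, so that $Y_m=z_m(v+m\mathbf b)$. Fix $x$ and vary $\mu$ and $\mathbf b$. Then $Y_m$ fills a dense subset of the hyperplane $\{\varpi=\sigma\pi\}$ in $T$, where
\[
\sigma=(1-m)\varpi(v)-\frac{2m\Delta}{\zeta_1-\zeta_2}\cdot\frac{\mathsf T''(x)}{\mathsf T'(x)^2}.
\]
The identities $(1-x^2)\mathsf T''=x\mathsf T'-m^2\mathsf T$ and $(1-x^2)\mathsf T'^2=m^2(1-\mathsf T^2)$ give
\[
\frac{\mathsf T''(x)}{\mathsf T'(x)^2}=\frac{x\mathsf T'(x)-m^2\chi}{m^2(1-\chi^2)},\qquad
\big(x\mathsf T'(x)\big)^2=m^2(1-\chi^2)\frac{x^2}{1-x^2}.
\]
So $\sigma$ determines $x^2$, and it takes at least $m/2$ values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Affine}]
By Lemma \ref{Lem:Cross} we may assume that $X$ is smooth and has a cross. Lemmas \ref{Lem:Chebyshev} and \ref{Lem:Gluing} give an affine line of every degree. Suppose that those with degree in an infinite set $\mathcal M$ lie in a hypersurface. None of them lies in $X$, so we may assume that this hypersurface does not contain $X$. Its affine equation then vanishes at the points $\eps Y_m\in X$ given by Lemma \ref{Lem:Gluing}, for $m\in\mathcal M$. Modify the equation as in Remark \ref{Rem:Leading}, divide by $\eps^{\deg\phi_0}$, and set $\eps=0$. We find that $\phi_0(Y_m)=0$ for every regular model with degree in $\mathcal M$. By Lemma \ref{Lem:Chebyshev}, the nonzero form $\phi_0|_T$ vanishes on infinitely many hyperplanes, a contradiction.
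\end{proof}

\begin{example}[A quartic equation with dense polynomial solutions]
The last proof applies to every irreducible hypersurface with a cross. Adding $y_3^4$ to \eqref{Eq:Cross} for $n=2$ does not change the differentials at $v$ and $w$, and it gives a smooth quartic surface. Hence the equation
\[
x_0^3y_3+x_0^2y_1y_2+y_1^4+y_2^4+y_3^4=1
\]
has solutions in $\overline{\mathbb Q}[t]$ of every degree, and their images are Zariski dense in the affine threefold it defines.
\end{example}

\end{document}
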